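\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\d{\partial}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}

\title[Non-Reducibility at Every Frequency]{Absolutely Continuous Floquet Spectrum and Non-Reducibility at Every Frequency for the Dynamic Schr\"odinger Equation on a Closed Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation on a closed Riemannian manifold, with a smooth potential which is periodic or quasi-periodic in time. On the standard torus and on Zoll manifolds, KAM theory shows that small potentials give a reducible equation, with pure point quasi-energy spectrum, for most frequencies. We show that this is false for general closed manifolds. On an explicit nilmanifold, a potential depending on time and on one distinguished angle gives a reducible equation only if it is the sum of a function of time and a function of space. Every other such potential, however small, produces Lebesgue spectrum of infinite multiplicity. This holds for every period in the periodic case, and for every Diophantine frequency vector in the quasi-periodic case. The proof uses Gaussian beams whose frequency increases with time.
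\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the Problem}
Let $(M,g)$ be a closed Riemannian manifold. We write $\T=\R/\Z$, $D=-i\d$ and $\norm{u}_{H^\sigma}=\norm{(1-\Delta_g)^{\sigma/2}u}$, where a norm without subscript is an $L^2$-norm. Given a potential $V\in C^\infty(\T^\nu\times M;\R)$, a frequency $\omega\in\R^\nu$ and a phase $\theta\in\T^\nu$, consider the equation
\begin{equation}\label{eq}
i\d_tu+\Delta_gu-V(\theta+\omega t,x)u=0\quad\textrm{in }\R\times M,
\end{equation}
and denote its propagator by $S_\theta(t,t')$. We call $\omega$ \emph{Diophantine} if there is $C>0$ such that $\abs{j\cdot\omega}\geq C^{-1}\abs{j}^{-C}$ for all $j\in\Z^\nu\setminus\{0\}$. Almost every $\omega$ is Diophantine. In the periodic case $\nu=1$, every $\omega\neq0$ is Diophantine.

The \emph{quasi-energy operator} $K=\omega\cdot D_\theta-\Delta_g+V$ is the self-adjoint operator on $L^2(\T^\nu;L^2(M))$ defined by
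\begin{equation}\label{Kdef}
(e^{-itK}\Psi)(\theta+\omega t)=S_\theta(t,0)\Psi(\theta).
\end{equation}
For $\nu=1$ one also has the \emph{Floquet operator} $\mathcal F_\theta=S_\theta(\abs{\omega}^{-1},0)$. Equation (\ref{eq}) is \emph{reducible} if
\[S_\theta(t,0)=\mathcal V(\theta+\omega t)\,e^{-itH_\infty}\,\mathcal V(\theta)^{-1}\]
for a measurable family of unitary operators $\mathcal V(\theta)$ and a self-adjoint operator $H_\infty$ with an orthonormal basis of eigenvectors. In that case $K$ is unitarily equivalent to $\omega\cdot D_\theta+H_\infty$, so its spectrum is pure point.

For $V=0$ the spectrum of $K$ is pure point, and the quantum stability problem asks how much of this survives when $V\neq0$. We consider two forms of the problem on a general closed manifold.
\begin{itemize}
\item[(Q1)] Is the equation with potential $\varepsilon V$ reducible for small $\varepsilon$ and most $\omega$?
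\item[(Q2)] In the periodic case, is the absolutely continuous spectrum always empty?
\end{itemize}
We answer both questions in the negative, with a real-analytic metric and potential.

\subsection{History of the Problem}
Enss and Veseli\'c \cite{EV} identified the point spectral subspace of the Floquet operator with the states whose trajectories are precompact. KAM methods were brought to the stability problem in \cite{Be} and \cite{Co}, and were extended to unbounded perturbations of one-dimensional operators in \cite{BG}. In higher dimensions, Eliasson and Kuksin \cite{EK} answered (Q1) positively for analytic potentials on the standard torus. Feola, Gr\'ebert and Nguyen \cite{FGN} did so on Zoll manifolds. For (Q2), Howland \cite{Ho}, Nenciu \cite{N} and Joye \cite{J} excluded absolutely continuous spectrum, for every period, when the gaps in the unperturbed spectrum grow.

A related form of stability is the bound $O(t^\varepsilon)$ on Sobolev norms. It was proved on tori in \cite{B2}, on Zoll manifolds in \cite{D1} and \cite{MR}, and for steep integrable systems in \cite{BL}. All of these results rely on a separation or clustering property of the unperturbed eigenvalues, and no such property is available for a general metric.

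In the opposite direction, solutions on tori with logarithmically growing norms are constructed in \cite{B1} and \cite{Ch}. Absolutely continuous Floquet spectrum occurs for forced harmonic oscillators \cite{EV}, \cite{GY}. The results closest to ours are those of Delort \cite{D2} and Maspero \cite{M}, who obtain polynomial growth from bounded periodic perturbations of operators with equally spaced eigenvalues. In \cite{M} the growth is derived from the absolutely continuous spectrum of a resonant average. In these last four works the driving frequency is tuned exactly to the spacing of the eigenvalues, so the examples are compatible with stability for most frequencies. We know of no earlier example of absolutely continuous quasi-energy spectrum for (\ref{eq}), even at a single frequency, and of no earlier counterexample to (Q1).

\subsection{A Torus Bundle Built from Polynomials}\label{geom}
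Let $\mathcal P$ be the space of triples of real polynomials in $a=(a_1,\dots,a_5)$ whose three components lie in the spans of
\[\{1,a_1,a_1^2,a_1^3,a_2,a_1a_2,a_5\},\qquad\{1,a_1,a_2,a_3,a_1a_2,a_1a_3\},\qquad\{1,a_1,a_3,a_4,a_1a_3,a_1a_4\}\]
respectively. Listing coefficients identifies $\mathcal P$ with the Euclidean space $\R^{19}$. Each list contains all divisors of its members, so the translations $B(a)\mu=\mu(\cdot+a)$ act on $\mathcal P$. The matrices $B(a)$ are unipotent and satisfy $B(a+a')=B(a)B(a')$. They have integer entries when $a\in\Z^5$.

On $\R^5\times(\R/2\pi\Z)^{19}$, with coordinates $(a,w)$, consider the metric and the action of $\Z^5$ given by
\begin{equation}\label{metric}
g_0=\abs{da}^2+\abs{B(a)^{-T}dw}^2,\qquad m\cdot(a,w)=\big(a+m,B(m)^Tw\big).
\end{equation}
The action is free, proper and cocompact. It preserves each $da_j$ and each component of $B(a)^{-T}dw$. The quotient $(M_0,g_0)$ is therefore a closed, parallelisable, real-analytic Riemannian manifold of dimension $24$, with volume form $da\,dw$. It is a nilmanifold. Our distinguished angle is
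\[z:M_0\rightarrow\T,\qquad z=a_4\bmod 1.\]
We say that $F\in C^\infty(\T^\nu\times\T;\R)$ is \emph{separated} if $F(\theta,z)=\phi_1(\theta)+\phi_2(z)$ for some functions $\phi_1,\phi_2$.

\subsection{Main Results}

\begin{theorem}\label{t1}
Let $(M,g)=(M_0,g_0)$, let $\omega$ be Diophantine, and let $V(\theta,x)=F(\theta,z(x))$ with $F\in C^\infty(\T^\nu\times\T;\R)$. Then (\ref{eq}) is reducible if and only if $F$ is separated. If $F$ is not separated, the following hold.
\begin{itemize}
\item[(i)] The absolutely continuous part of $K$ is unitarily equivalent to multiplication by the variable on $L^2(\R;\ell^2)$.
\item[(ii)] If $\nu=1$, then for each $\theta$ there are $u_0,u_1,\ldots\in C^\infty(M)$ such that the functions $\mathcal F_\theta^{\,j}u_n$, $j\in\Z$, $n\geq0$, are orthonormal. In particular, the absolutely continuous spectrum of $\mathcal F_\theta$ is the whole unit circle.
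\item[(iii)] There is $\kappa>0$ such that, for each $\theta$, equation (\ref{eq}) has a smooth solution with $(\kappa t)^{-\sigma/2}\norm{u(t)}_{H^\sigma}\rightarrow1$ as $t\rightarrow\infty$, for all $\sigma\geq0$. Moreover, $\liminf_{t\rightarrow\infty} t^{-\sigma/2}\norm{S_\theta(t,0)\tilde u}_{H^\sigma}>0$ for all $\tilde u$ in an open dense subset of $H^\sigma$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t2}
Every closed manifold $M$ of dimension at least $49$ admits a smooth metric $g$, a non-empty open set $\mathcal O$, and a smooth map $z$ from a neighbourhood of $\overline{\mathcal O}$ to $\T$, with the following property. Suppose that $\omega$ is Diophantine and that $V(\theta,x)=F(\theta,z(x))$ for $x\in\mathcal O$, where $F$ is not separated. Then (\ref{eq}) is not reducible, and (i)--(iii) hold.
\end{theorem}

For instance, the potential $\varepsilon\cos2\pi(z-\omega t)$ on $M_0$ produces absolutely continuous spectrum for all $\varepsilon\neq0$ and all $\omega\neq0$. This settles (Q1) and (Q2). Theorem \ref{t2} applies to tori and spheres of high dimension, so the choice of metric in the reducibility theorems above is essential. The linear growth of energy in (iii) is the fastest possible, since $\frac{d}{dt}\pair{(-\Delta_g+V)u,u}=\pair{(\omega\cdot\d_\theta V)u,u}$ is bounded. We do not claim that the spectrum is purely absolutely continuous, or that the conclusions persist under perturbations of $V$ in all the space variables. We have not tried to minimise the dimensions.

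Our beams resemble those in Tetlow's work \cite{T} on an inverse problem for the dynamic Schr\"odinger equation. There, Gaussian beams $e^{is(\Psi-st)}a$ of width $s^{-1/2}$ are constructed to high order and corrected to exact solutions by an energy estimate. Such a beam moves so fast that, at each instant, it senses the time-dependent coefficients only along one geodesic. In \cite{T} this is used to measure the coefficients. Here the potential steers the beam. Our beams run at speed comparable to $s$ almost along the level sets of $z$, and the potential pushes them from one level set to the next. The geometry of $M_0$ makes the frequency $s$ grow as they cross the level sets. Thus the high frequency limit becomes the limit $t\rightarrow\infty$ of a single solution.

Several other ingredients are classical. The passage from a nilmanifold to an operator with polynomial potential comes from the representation theory of nilpotent groups \cite{CG}. Wave packets along classical trajectories are treated in \cite{Ha} and \cite{R}. The capture of a particle by a moving potential well is the principle of phase stability of Veksler and McMillan \cite{Mc}. Integration backwards from infinite time is Cook's method, and it was used to obtain growing norms in \cite{FR}.

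Section 2 contains an energy estimate and reduces (\ref{eq}) to an equation on $\R^5$. The beams are built in Section 3. Section 4 proves Theorem \ref{t1}, and Section 5 proves Theorem \ref{t2}.

\section{The Forward Problem}

Multiplication by $V(\theta,\cdot)$ is bounded on every $H^\sigma$. Hence the Dyson series defines $S_\theta(t,t')$ on each of these spaces, and shows that it is continuous in $\theta$. It is unitary on $L^2(M)$. The next result, valid on any closed manifold, will turn approximate solutions into exact ones.

\begin{proposition}\label{p1}
Let $k\geq0$ be an integer and $t_0\geq1$. Suppose that $\rho\in C([t_0,\infty);H^{2k})$ satisfies $\norm{\rho(t)}_{H^{2k}}\leq t^{-2k-2}$. Then the equation
\[\big(D_t-\Delta_g+V(\theta+\omega t,\cdot)\big)R=\rho\]
has a solution with $\norm{R(t)}_{H^{2k}}\leq Ct^{-1}$ for $t\geq t_0$, where $C$ does not depend on $\theta$ or $\rho$.
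\end{proposition}

\begin{proof}
Let $u$ be a smooth solution of (\ref{eq}) and let $k\geq1$. The commutator $[(1-\Delta_g)^k,V]$ has order $2k-1$, so interpolation gives
\[\abs{\frac{d}{dt}\norm{u}_{H^{2k}}}\leq C\norm{u}_{H^{2k-1}}\leq C\norm{u}_{H^{2k}}^{1-\frac1{2k}}\norm{u}^{\frac1{2k}}.\]
Since $\norm{u}$ is constant, integrating shows that the norm of $S_\theta(t,t')$ on $H^{2k}$ is at most $C(1+\abs{t-t'})^{2k}$. This is also true for $k=0$. We may therefore take $R(t)=-i\int_t^\infty S_\theta(t,t')\rho(t')\,dt'$.
\end{proof}

We next describe a family of invariant subspaces of $L^2(M_0)$, indexed by integers $p\neq0$ and $q\geq1$. Put
\[L_1(a)=a_3-qa_2,\qquad L_2(a)=pa_4-qa_3,\qquad P_1(a)=a_5-3a_1a_2+qa_1^3,\]
and let $P=(P_1,a_1L_1,a_1L_2)$, an element of $\mathcal P$ with integer coefficients. The entries of $B(a)P$ are the coefficients, with respect to $x\in\R^5$, of the polynomials
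\begin{equation}\label{taylor}\begin{split}
P_1(a+x)&=P_1(a)+3(qa_1^2-a_2)x_1-3a_1x_2+x_5+3qa_1x_1^2-3x_1x_2+qx_1^3,\\
(a_1+x_1)L_j(a+x)&=a_1L_j(a)+L_j(a)x_1+a_1L_j(x)+x_1L_j(x),\qquad j=1,2.
\end{split}\end{equation}
Summing their squares, we find that $U(a):=\abs{B(a)P}^2$ is given by
\begin{equation}\label{U}
U=P_1^2+9(a_2-qa_1^2)^2+(1+a_1^2)(L_1^2+L_2^2)+\Lambda a_1^2+\Lambda_0,
\end{equation}
where $\Lambda=10+11q^2+p^2$ and $\Lambda_0=11+3q^2+p^2$. Let $H=-\Delta_a+U(a)$ on $\R^5$.

\begin{proposition}\label{p2}
For $f\in C_0^\infty(\R^5)$, the formula
\[Jf(a,w)=(2\pi)^{-19/2}\sum_{m\in\Z^5}f(a+m)\,e^{i(B(m)P)\cdot w}\]
defines a smooth function on $M_0$. The map $J$ preserves $L^2$-inner products, and
\[-\Delta_{g_0}Jf=JHf,\qquad F(\theta,z)Jf=J\big(F(\theta,a_4)f\big).\]
\end{proposition}

\begin{proof}
The sum is locally finite, and the action (\ref{metric}) permutes its terms. By (\ref{taylor}), the vector $B(m)P$ determines in turn $m_1$, $m_2$, $m_3$, $m_4$ and $m_5$. Thus the characters $e^{i(B(m)P)\cdot w}$ are distinct, and Parseval's identity on the fundamental domain $\{a\in[0,1)^5\}$ shows that $J$ is isometric.

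Since the volume form is $da\,dw$, we have $-\Delta_{g_0}=-\Delta_a+\abs{B(a)D_w}^2$. On the term with index $m$, the second operator acts as multiplication by $\abs{B(a)B(m)P}^2=U(a+m)$. This proves the first identity. The second holds because $F$ is periodic in its last variable.
\end{proof}

It therefore suffices to construct approximate solutions of
\begin{equation}\label{red}
\big(D_t+H+F(\theta+\omega t,a_4)\big)f=0\quad\textrm{on }\R^5.
\end{equation}
The first three terms of (\ref{U}) vanish on the curve
\begin{equation}\label{gamma}
\gamma(s)=\big(s,\ qs^2,\ q^2s^2,\ \beta s^2,\ 2qs^3\big),\qquad\beta=q^3/p,
\end{equation}
so $U$ has a narrow valley along $\gamma$. The following picture motivates the construction, although the proofs do not rely on it. Along the valley, $U$ is a linear function of $a_4$, with a slope $\Lambda/\beta$ that we can adjust by choosing $p$ and $q$. The coordinate $a_5$ moves about $s$ times faster than $a_4$, so $a_4$ behaves like the position of a particle with mass of order $s^2$. So heavy a particle responds only to the part of $F$ that travels with it, and a well of that part can carry it uphill for ever.

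\section{Construction of Gaussian Beam Solutions}

Throughout this section $\omega$ is Diophantine and $F$ is not separated. Then some Fourier coefficient $\widehat F(j_0,l_0)$ with $j_0\neq0$ and $l_0\neq0$ is non-zero. Set
\[\ell=-j_0/l_0,\qquad v=\ell\cdot\omega\neq0,\qquad \T_\ast=\R^\nu/l_0\Z^\nu,\]
and let $d\varphi$ be the invariant probability measure on $\T_\ast$. The part of $F$ that travels with velocity $v$ is
\[W(z)=\int_{\T_\ast}F(\varphi,z+\ell\cdot\varphi)\,d\varphi.\]
It is periodic and non-constant, since $\widehat W(l_0)=\widehat F(j_0,l_0)$. We first choose the valley so that $W$ can hold a particle in it.

\begin{lemma}\label{l1}
There are $z_0\in\R$ and integers $p\neq0$, $q\geq1$ such that, with $\alpha=v/(2\beta)$,
\begin{equation}\label{balance}
\alpha>0,\qquad W''(z_0)>0,\qquad\beta W'(z_0)+\Lambda+9q^2\alpha^2=0.
\end{equation}
\end{lemma}

\begin{proof}
The function $W'$ takes both signs. Consider a maximal interval on which $vW'<0$. As $W'$ vanishes at both ends, $W''$ is positive somewhere inside. Hence the values of $-W'$ at points where $W''>0$ include an open interval $I$ of numbers with the sign of $v$. Now
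\[\frac{\Lambda+9q^2\alpha^2}{\beta}=\frac pq\Big(11+\frac{p^2}{q^2}\Big)+\frac{10p}{q^3}+\frac{9v^2p^3}{4q^7}.\]
Choose $\lambda\in\R$ with $\lambda(11+\lambda^2)\in I$, and note that $\lambda$ has the sign of $v$. If $q\rightarrow\infty$ and $p/q\rightarrow\lambda$, then eventually the right-hand side lies in $I$ and $pv>0$.
\end{proof}

Fix such $z_0,p,q$, and put $\kappa=-vW'(z_0)>0$. For $\theta\in[0,1]^\nu\subset\R^\nu$, define the frequency $s(t)>0$, the width $h(t)$ and the centre $c(t)$ of the beam by
\begin{equation}\label{sdef}
\beta s^2=z_0+\ell\cdot(\theta+\omega t),\qquad h=s^{-1/2},\qquad c=\gamma(s).
\end{equation}
We take $t\geq t_0$, where $t_0\geq1$ is so large that $s>1$ for all such $\theta$. Then $\dot s=\alpha/s$ and $\dot h=-\frac\alpha2h^5$, and $h$ is comparable to $t^{-1/4}$. By (\ref{balance}),
\begin{equation}\label{rate}
(\Lambda+9q^2\alpha^2)s^2=\kappa t+O(1).
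\end{equation}
Write $x=a-c(t)$, and introduce coordinates $(y,\zeta)\in\R^4\times\R$ by $x=h(y,0)+h^3\zeta\gamma'(s)$. With $\eta=(0,2q,2q^2,2\beta)$, this reads
\begin{equation}\label{coord}
x_1=hy_1+h^3\zeta,\qquad x_j=h(y_j+\eta_j\zeta)\quad(j=2,3,4),\qquad x_5=6qh^{-1}\zeta,
\end{equation}
so that $dx=6qh^3\,dy\,d\zeta$.

The profile of the beam is governed by two harmonic oscillators. Since $L_1,L_2$ involve only the first four coordinates, we may define the positive definite quadratic form
\[Q(y)=36q^2y_1^2+9y_2^2+L_1(y)^2+L_2(y)^2.\]
Let $\Omega_0(y)$ be the normalised positive ground state of $-\Delta_y+Q$, which is an even Gaussian. Let $\psi_0,\psi_1,\dots$ be the normalised eigenfunctions of
\[\mathcal M=-(6q)^{-2}\d_\zeta^2+2\beta^2W''(z_0)\zeta^2,\]
with simple eigenvalues $\mu_0<\mu_1<\cdots$. Finally, let $\chi_h=\chi(h^{1/2}y,h^{1/2}\zeta)$, where $\chi$ is real, smooth, supported in the unit ball and equal to $1$ near the origin.

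\begin{proposition}\label{p3}
For each $n\geq0$ and $\theta\in[0,1]^\nu$ there is a real function $\Theta(t)$ such that
\begin{equation}\label{lead}
f_{n,\theta}(t,a)=e^{i(\frac12\dot c\cdot x+\Theta(t))}(6qh^3)^{-1/2}\chi_h\,\Omega_0(y)\psi_n(\zeta)
\end{equation}
is the leading term of approximate solutions of (\ref{red}) of every order. More precisely, for each $N\geq5$ there is $f^N\in C^\infty([t_0,\infty)\times\R^5)$, supported in the support of $\chi_h$ and continuous in $\theta$, such that for every integer $k\geq0$
\begin{align}
\norm{H^k\big(D_t+H+F(\theta+\omega t,a_4)\big)f^N(t)}&=O(h^{N-1-4k}),\label{e1}\\
\norm{H^kf^N(t)-(\kappa t)^kf^N(t)}&=O(t^{k-\frac12}),\label{e2}\\
\norm{f^N(t)-f_{n,\theta}(t)}&=O(h),\label{e3}
\end{align}
uniformly in $\theta$.
\end{proposition}

\begin{proof}
We look for a solution of the form
\begin{equation}\label{ansatz}
f=e^{i(\frac12\dot c\cdot x+\vartheta(t))}(6qh^3)^{-1/2}\,b(h;\varphi,y,\zeta),\qquad\varphi=\theta+\omega t\in\T_\ast.
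\end{equation}
In the first three steps, $O(h^j)$ denotes a finite or formal Laurent series in $h$ with no powers below $h^j$.

\medskip\noindent\emph{Step 1: the equation for the amplitude.}
Passing to the variable $x$ and conjugating by $e^{i\dot c\cdot x/2}$ turns $D_t-\Delta_a$ into
\[D_t-\Delta_x+\tfrac12\ddot c\cdot x-\tfrac14\abs{\dot c}^2.\]
Here $\dot c=\alpha(s^{-1},2q,2q^2,2\beta,6qs)$ and $\ddot c=\alpha^2(-s^{-3},0,0,0,6qs^{-1})$. In the coordinates (\ref{coord}),
\begin{equation}\label{kin}
\tfrac12\ddot c\cdot x=18q^2\alpha^2h\zeta+O(h^7),\qquad\Delta_x=h^{-2}\Delta_y+\frac{h^2}{36q^2}\big(\d_\zeta-\eta\cdot\d_y-h^2\d_{y_1}\big)^2.
\end{equation}
Taking account of the factor $h^{-3/2}$, the derivative $D_t$ at fixed $x$ acts on $b$ as
\begin{equation}\label{time}
\omega\cdot D_\varphi+\frac{i\alpha}2h^4(h\d_h+Y),\qquad Y=\zeta\d_\zeta-y\cdot\d_y-2\zeta\,\eta\cdot\d_y-4h^2\zeta\d_{y_1}-\frac32.
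\end{equation}
The operator $Y$ is skew-symmetric with respect to $dy\,d\zeta$.

We next expand $U$ at $a=\gamma(s)+x$. The forms $L_j$ vanish on $\gamma(s)$ and on $\gamma'(s)$. Using (\ref{taylor}) and (\ref{coord}), we obtain
\begin{align*}
P_1(a)&=-3sx_2+x_5+3qsx_1^2-3x_1x_2+qx_1^3\\
&=-3h^{-1}y_2+3qy_1^2-3h^2y_1y_2+qh^3y_1^3+O(h^4),\\
a_2-qa_1^2&=x_2-2qsx_1-qx_1^2=-2qh^{-1}y_1+hy_2-qh^2y_1^2+O(h^4),\\
L_j(a)&=hL_j(y),\\
a_1^2&=(h^{-2}+hy_1)^2+2h\zeta+O(h^4).
\end{align*}
The displayed terms of the first three expansions do not contain $\zeta$. Substituting in (\ref{U}) gives
\begin{equation}\label{Uexp}
U=\Lambda h^{-4}+h^{-2}Q(y)+\sum_{j=-1}^2h^jU_j(y)+2\Lambda h\zeta+O(h^3),
\end{equation}
where the $U_j$ are real polynomials in $y$ alone.

Lastly, put $\xi=y_4+2\beta\zeta$. By (\ref{sdef}) we have $a_4=z_0+\ell\cdot(\theta+\omega t)+h\xi$, so the potential has the Taylor series
\begin{equation}\label{Fexp}
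\sum_{j\geq0}h^jF_j(\varphi)\xi^j,\qquad F_j(\varphi)=\frac1{j!}\d_z^jF(\varphi,z_0+\ell\cdot\varphi).
\end{equation}
The mean of $F_j$ over $\T_\ast$ is $W^{(j)}(z_0)/j!$. In particular, $F_1^\circ=F_1-W'(z_0)$ has mean zero. By (\ref{balance}), the terms of order $h$ which involve $\zeta$ combine as follows:
\[F_1\xi+2\Lambda\zeta+18q^2\alpha^2\zeta=F_1^\circ\xi+W'(z_0)y_4.\]

We now require the phase to satisfy
\begin{equation}\label{phase}
\dot\vartheta=\tfrac14\abs{\dot c}^2-\Lambda s^2-F_0(\varphi)-E(h),
\end{equation}
where the scalar $E(h)$ is still to be chosen. Then (\ref{red}) becomes $(\mathcal L-E)b=0$, with
\begin{equation}\label{L}
\mathcal L=\mathcal A+\omega\cdot D_\varphi+hF_1^\circ\xi+h^2\mathcal L_2+h^3\mathcal B+\frac{i\alpha}2h^5\d_h
\end{equation}
and
\begin{align*}
\mathcal A&=h^{-2}(-\Delta_y+Q)+\sum_{j=-1}^2h^jU_j(y)+hW'(z_0)y_4,\\
\mathcal L_2&=F_2\xi^2-(6q)^{-2}(\d_\zeta-\eta\cdot\d_y)^2.
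\end{align*}
The remainder $\mathcal B$ is a power series in $h$. Its terms are symmetric differential operators in $(y,\zeta)$, with coefficients polynomial in $(y,\zeta)$ and smooth in $\varphi$. None of these operators depends on $\theta$.

\medskip\noindent\emph{Step 2: the transport equations.}
Let $\mathcal X$ be the space of products of $\Omega_0(y)\psi_0(\zeta)$ with polynomials in $(y,\zeta)$ whose coefficients lie in $C^\infty(\T_\ast)$. Let $\mathcal X_0$ be the space of finite linear combinations of the $\psi_j$. The operator $\mathcal L$ acts on formal Laurent series with coefficients in $\mathcal X$. Its commutator with $h^j$ is $\frac{i\alpha j}2h^{j+4}$, which will always be absorbed in the remainders below. Define $\Pi:\mathcal X\rightarrow\mathcal X_0$ by
\[\Pi r(\zeta)=\int_{\T_\ast}\int_{\R^4}r(\varphi,y,\zeta)\Omega_0(y)\,dy\,d\varphi.\]

Let $e_{-2}$ be the lowest eigenvalue of $-\Delta_y+Q$, and put $\mathcal N=-\Delta_y+Q-e_{-2}$. This operator is diagonal in a basis of Hermite functions. Hence it is invertible on those polynomial multiples of $\Omega_0$ which are orthogonal to $\Omega_0$. The Rayleigh--Schr\"odinger recursion therefore gives formal series
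\[\Omega=\sum_{j\geq0}h^j\Omega_j(y),\qquad e=\sum_{j\geq-2}h^je_j,\qquad\mathcal A\Omega=e\Omega,\]
where each $\Omega_j$ is a polynomial multiple of $\Omega_0$. Indeed, the equation for $\Omega_j$ has the form $\mathcal N\Omega_j=e_{j-2}\Omega_0+(\textrm{known terms})$, and $e_{j-2}$ is chosen to make the right-hand side orthogonal to $\Omega_0$.

We first remove errors in the kernel of $\Pi$. If $r\in\mathcal X$ and $\Pi r=0$, write $r=r_1+\Omega_0r_2(\varphi,\zeta)$, where $r_1$ is orthogonal to $\Omega_0$ in $y$. Then $r_2$ has mean zero in $\varphi$. As $\omega$ is Diophantine, $\omega\cdot D_\varphi$ is invertible on smooth functions of mean zero, and we may set
\[\mathcal Gr=h^2\mathcal N^{-1}r_1+\Omega\,(\omega\cdot D_\varphi)^{-1}r_2.\]
The operator $\mathcal A-e=h^{-2}\mathcal N+O(h^{-1})$ annihilates the second term. Hence (\ref{L}) gives
\begin{equation}\label{G}
(\mathcal L-e)\mathcal Gr=r+O(h).
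\end{equation}

To deal with the remaining errors, we claim that there is a constant $c_\ast$ with the following property. For each $\psi\in\mathcal X_0$ there is a series $\mathcal T\psi=\Omega_0\psi+O(h)$ such that
\begin{equation}\label{T}
(\mathcal L-e)\mathcal T\psi=h^2\Omega_0(\mathcal M+c_\ast)\psi+O(h^3).
\end{equation}
Indeed, $(\mathcal L-e)(\Omega\psi)=hr+O(h^2)$, where $r=F_1^\circ\xi\Omega_0\psi$ satisfies $\Pi r=0$. Writing $\Phi=(\omega\cdot D_\varphi)^{-1}F_1^\circ$, we have
\[\mathcal Gr=h^2F_1^\circ\,\mathcal N^{-1}(y_4\Omega_0)\,\psi+2\beta\Phi\,\Omega\,\zeta\psi.\]
Collecting terms in (\ref{L}), we find $(\mathcal L-e)(\Omega\psi-h\mathcal Gr)=h^2r'+O(h^3)$, where
\[r'=\mathcal L_2(\Omega_0\psi)+F_1^\circ\Big(y_4\Omega_1-(U_{-1}-e_{-1})\mathcal N^{-1}(y_4\Omega_0)\Big)\psi-2\beta F_1^\circ\Phi\,\xi\zeta\,\Omega_0\psi.\]
Both $F_1^\circ$ and $F_1^\circ\Phi=\frac12\omega\cdot D_\varphi(\Phi^2)$ have mean zero, so only the first term contributes to $\Pi r'$. In that term, the mixed products $y_4\zeta$ and $\d_\zeta\,\eta\cdot\d_y$ contribute nothing, because $\Omega_0$ is even. Therefore
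\[\Pi r'=(\mathcal M+c_\ast)\psi,\qquad c_\ast=\tfrac12W''(z_0)\norm{y_4\Omega_0}^2+(6q)^{-2}\norm{\eta\cdot\d_y\Omega_0}^2.\]
By (\ref{G}), the series $\mathcal T\psi=\Omega\psi-h\mathcal Gr-h^2\mathcal G(r'-\Omega_0\Pi r')$ satisfies (\ref{T}).

\medskip\noindent\emph{Step 3: a formal solution.}
Start from $b=\mathcal T\psi_n$ and $E=e+h^2(\mu_n+c_\ast)$. By (\ref{T}), the following holds with $j=3$ and some $r\in\mathcal X$:
\begin{equation}\label{ind}
b=\Omega_0\psi_n+O(h),\qquad E=e+h^2(\mu_n+c_\ast)+O(h^3),\qquad(\mathcal L-E)b=h^jr+O(h^{j+1}).
\end{equation}
Suppose that (\ref{ind}) holds for some $j\geq3$. Since $\mu_n$ is simple, we can write $\Pi r=\lambda\psi_n+(\mathcal M-\mu_n)\psi$ with $\lambda\in\C$ and $\psi\in\mathcal X_0$. From (\ref{G}) and (\ref{T}),
\begin{align*}
(\mathcal L-E)\big(h^{j-2}\mathcal T\psi\big)&=h^j\Omega_0(\Pi r-\lambda\psi_n)+O(h^{j+1}),\\
(\mathcal L-E)\big(h^j\mathcal G(r-\Omega_0\Pi r)\big)&=h^j(r-\Omega_0\Pi r)+O(h^{j+1}).
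\end{align*}
Replacing $b$ by $b-h^{j-2}\mathcal T\psi-h^j\mathcal G(r-\Omega_0\Pi r)$ and $E$ by $E+\lambda h^j$, we obtain (\ref{ind}) with $j+1$ in place of $j$. Each coefficient is changed only finitely often. We thus arrive at formal series
\[b=\sum_{j\geq0}h^jb_j,\qquad E=\sum_{j\geq-2}h^jE_j,\qquad b_0=\Omega_0\psi_n,\qquad(\mathcal L-E)b=0.\]

Every term of (\ref{L}) except the last is symmetric in $L^2(d\varphi\,dy\,d\zeta)$. Pairing the equation with $b$ in this space and taking imaginary parts gives the identity of formal series
\[(\operatorname{Im}E)\norm{b}^2=\frac\alpha4h^5\d_h\norm{b}^2.\]
As $\norm{b}^2=1+O(h)$, it follows that $E_j$ is real for $j\leq4$.

\medskip\noindent\emph{Step 4: truncation and estimates.}
Let $b^N$ and $E^N$ be the sums of the terms with $j\leq N$. Let $\Theta$ solve (\ref{phase}) with $E^4$ in place of $E$, and with $\Theta(t_0)=0$. It is real by Step 3. Since $h^5=-2\dot h/\alpha$ is integrable in time, the function
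\[\vartheta^N(t)=\Theta(t)+\int_t^\infty(E^N-E^4)\big(h(t')\big)\,dt'\]
is well defined. It solves (\ref{phase}) with $E^N$ in place of $E$, and $\abs{\vartheta^N-\Theta}\leq Ch$. Define $f^N$ by (\ref{ansatz}), with phase $\vartheta^N$ and amplitude $\chi_hb^N$. Then (\ref{e3}) is immediate.

The expansions (\ref{kin})--(\ref{Uexp}) are finite and exact. The remainder after $N$ terms in (\ref{Fexp}) is $h^N\xi^N$ times a function of $(\varphi,h\xi)$ with bounded derivatives of all orders. As $\mathcal L-E$ lowers the order in $h$ by at most two, Step 3 shows that the exact conjugated operator maps $b^N$ to $h^{N-1}$ times a bounded family in the Schwartz space $\mathcal S(\R^5_{y,\zeta})$. The cut-off does not change this, because $(1-\chi_h)b^N$ and its derivatives in $h$ and $\varphi$ vanish to infinite order in $\mathcal S$ as $h\rightarrow0$. This proves (\ref{e1}) for $k=0$.

Finally, on functions of the form (\ref{ansatz}), the operator $H$ acts on the amplitude as
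\[\tfrac14\abs{\dot c}^2+\alpha h^{-1}D_\zeta-\Delta_x+U=(\Lambda+9q^2\alpha^2)h^{-4}+h^{-2}H'_h,\]
where the operators $H'_h$ are equicontinuous on $\mathcal S$. Each application of $H$ therefore costs at most a factor $h^{-4}$, which gives (\ref{e1}). Together with (\ref{rate}), the same formula gives (\ref{e2}).
\end{proof}

\section{Determination of the Absolutely Continuous Spectrum}

We now prove Theorem \ref{t1}. Suppose first that $F=\phi_1(\theta)+\phi_2(z)$. We may assume that $\phi_1$ has mean zero, and then $\phi_1=\omega\cdot\d_\theta\phi$ for a smooth real $\phi$. Hence (\ref{eq}) is reducible, with $\mathcal V(\theta)=e^{-i\phi(\theta)}$ and $H_\infty=-\Delta_{g_0}+\phi_2(z)$.

From now on $F$ is not separated. It is enough to prove (i)--(iii), since (i) excludes reducibility. Given $k$, take $N\geq12k+9$ and let $\rho=(D_t-\Delta_{g_0}+V)Jf^N$. Proposition \ref{p2} and (\ref{e1}) give $\norm{\rho(t)}_{H^{2k}}\leq Ct^{-2k-2}$. With $R$ as in Proposition \ref{p1}, the function $u_{n,\theta}=Jf^N-R$ solves (\ref{eq}) for $t\geq t_0$, and we extend it to a solution for all $t$. By (\ref{e3}),
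\begin{equation}\label{asym}
\norm{u_{n,\theta}(t)-Jf_{n,\theta}(t)}\rightarrow0\quad\textrm{as }t\rightarrow\infty.
\end{equation}
Because the propagator is unitary, at most one solution satisfies (\ref{asym}). Thus $u_{n,\theta}$ does not depend on $k$ or $N$. It is therefore smooth, and (\ref{asym}) shows that $\norm{u_{n,\theta}(t)}=1$. The map $\theta\mapsto u_{n,\theta}(0)$ is continuous from $[0,1]^\nu$ to $L^2(M)$, being the uniform limit of $S_\theta(0,t)Jf^N(t)$ as $t\rightarrow\infty$.

We begin with (iii). Write $u=u_{0,\theta}$. By (\ref{e2}) and the bound on $R$,
\[\norm{(-\Delta_g)^ku(t)-(\kappa t)^ku(t)}=o(t^k)\quad\textrm{for every }k\geq1.\]
Hence the spectral measure of $-\Delta_g/(\kappa t)$ in the state $u(t)$ converges weakly to the point mass at $1$, and each of its moments stays bounded. This gives $(\kappa t)^{-\sigma/2}\norm{u(t)}_{H^\sigma}\rightarrow1$.

Next, let $\tilde u\in H^\sigma$ satisfy $\pair{\tilde u,u(0)}\neq0$, which is an open and dense condition. Let $\Pi_t$ be the spectral projection of $-\Delta_g$ onto $[\kappa t/2,\infty)$. Since $\norm{(1-\Pi_t)u(t)}\rightarrow0$, we have
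\[\abs{\pair{\tilde u,u(0)}}=\abs{\pair{S_\theta(t,0)\tilde u,u(t)}}\leq\norm{\Pi_tS_\theta(t,0)\tilde u}+o(1)\leq(\kappa t/2)^{-\sigma/2}\norm{S_\theta(t,0)\tilde u}_{H^\sigma}+o(1).\]
This completes the proof of (iii).

The spectral statements follow from the orthogonality of beams carried by different wells.

\begin{lemma}\label{l2}
Let $\theta,\theta'\in[0,1)^\nu$ and $\tau\in\R$ satisfy $\theta+\omega\tau-\theta'\in\Z^\nu$. Then
\[\pair{u_{n,\theta}(\tau),u_{n',\theta'}(0)}=0\]
unless both $n=n'$ and $\ell\cdot(\theta+\omega\tau-\theta')=0$.
\end{lemma}

We postpone the proof and first finish that of Theorem \ref{t1}. If $\nu=1$, apply the lemma with $\theta'=\theta$ and $\tau=j/\abs\omega$. As $\ell\neq0$, it shows that $\pair{\mathcal F_\theta^{\,j}u_{n,\theta}(0),u_{n',\theta}(0)}$ vanishes unless $j=0$ and $n=n'$. Thus $\mathcal F_\theta$ contains infinitely many orthogonal copies of the bilateral shift, which proves (ii).

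For general $\nu$, define unit vectors $\Psi_n\in L^2(\T^\nu;L^2(M))$ by $\Psi_n(\theta)=u_{n,\theta}(0)$ for $\theta\in[0,1)^\nu$. Let $\theta'$ denote the representative of $\theta+\omega\tau$ in $[0,1)^\nu$. By (\ref{Kdef}),
\[\pair{e^{-i\tau K}\Psi_n,\Psi_{n'}}=\int_{[0,1)^\nu}\pair{u_{n,\theta}(\tau),u_{n',\theta'}(0)}d\theta.\]
For $n\neq n'$ this vanishes for all $\tau$, so the cyclic subspaces generated by the $\Psi_n$ are mutually orthogonal. For $n=n'$ it vanishes when $\abs{v\tau}>\abs{\ell_1}+\cdots+\abs{\ell_\nu}$. The spectral measure of $\Psi_n$ therefore has a continuous, compactly supported Fourier transform. By Fourier inversion it has a density which extends to an entire function. This density has integral $1$, so it is positive outside a discrete set.

It follows that, on each cyclic subspace, $K$ is unitarily equivalent to multiplication by the variable on $L^2(\R)$. There are infinitely many such subspaces and the Hilbert space is separable. Hence the absolutely continuous part of $K$ has countably infinite multiplicity almost everywhere on $\R$, which is (i). Only Lemma \ref{l2} is left to prove.

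\begin{proof}[Proof of Lemma \ref{l2}]
The functions $u_{n,\theta}(t+\tau)$ and $u_{n',\theta'}(t)$ solve the same equation, so their inner product does not depend on $t$. By (\ref{asym}) and Proposition \ref{p2}, it equals
\begin{equation}\label{lim}
\lim_{t\rightarrow\infty}\pair{f_{n,\theta}(t+\tau),f_{n',\theta'}(t)}_{L^2(\R^5)}.
\end{equation}
By (\ref{sdef}), the $a_4$-coordinates of the centres of these two beams differ by the constant $\delta=\ell\cdot(\theta+\omega\tau-\theta')$. On the support of either beam, $a_4$ lies within $Ch^{1/2}$ of its value at the centre. If $\delta\neq0$, the supports are therefore disjoint for large $t$, and (\ref{lim}) vanishes.

If $\delta=0$, the two beams have the same $s$, $h$, $c$ and $\dot c$, and hence the same coordinates $(y,\zeta)$. By (\ref{lead}), the modulus of (\ref{lim}) is then $\abs{\pair{\psi_n,\psi_{n'}}}$, which vanishes for $n\neq n'$.
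\end{proof}

\section{Proof of Non-Reducibility on Arbitrary Manifolds}

We place $M_0$ inside the given manifold and choose a metric which confines the beams near it.

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\dim M=24+d$, with $d\geq25$. By Whitney's theorem, $M_0$ embeds in a coordinate ball of $M$. Its normal bundle is stably trivial, because $M_0$ is parallelisable. A stably trivial vector bundle whose rank exceeds the dimension of the base is trivial \cite[Lemma 3.5]{KM}. We may thus identify a tubular neighbourhood of $M_0$ with $M_0\times\{r\in\R^d:\abs r<2\}$. Let $\mathcal O=M_0\times\{\abs r<1\}$, and pull $z$ back from $M_0$.

Let $Z(r)$ be the following diagonal matrix on $\mathcal P$. In the first component, it multiplies the coefficient of $a_2$ by $(1+\abs r^2)^{1/2}$ and the coefficient of $a_5$ by $(1+\abs r^2)^{-1/2}$. It fixes all other coefficients. The metric
\[\abs{da}^2+\abs{dr}^2+\abs{Z(r)^{-1}B(a)^{-T}dw}^2\]
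is invariant under the action (\ref{metric}) and has volume form $da\,dr\,dw$. Let $g$ be any smooth metric on $M$ which agrees with it on $\mathcal O$.

In $\mathcal O$ we have $-\Delta_g=-\Delta_{a,r}+\abs{Z(r)B(a)D_w}^2$. Therefore Proposition \ref{p2} holds for $f\in C_0^\infty(\R^5\times\{\abs r<1\})$, with $Jf$ extended by zero outside $\mathcal O$. By (\ref{taylor}), the reduced operator is now
\[H=-\Delta_{a,r}+U(a)+9a_1^2\abs r^2-\frac{\abs r^2}{1+\abs r^2}.\]
Set $r=hy'$. The new terms of $H$ become
\[h^{-2}\big(-\Delta_{y'}+9\abs{y'}^2\big)+18hy_1\abs{y'}^2-h^2\abs{y'}^2+O(h^3),\]
and none of the displayed terms contains $\zeta$. Replace the normalising factor in (\ref{ansatz}) by $(6qh^{3+d})^{-1/2}$. This adds the skew-symmetric operator $-y'\cdot\d_{y'}-d/2$ to $Y$.

The equation for the amplitude then has exactly the form (\ref{L}), with $(y,y')$ in place of $y$ and the positive definite form $Q(y)+9\abs{y'}^2$ in place of $Q$. Steps 2 and 3 in the proof of Proposition \ref{p3} use only this structure. In Step 4, the Taylor remainder of $\abs r^2/(1+\abs r^2)$ is estimated in the same way as that of $F$. The cut-off, now taken in $(y,y',\zeta)$, keeps the beams in the set $\abs r\leq h^{1/2}<1$, where $V=F(\theta,z)$.

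Thus Propositions \ref{p1}, \ref{p2} and \ref{p3} all hold on $(M,g)$. The proofs of (i)--(iii) in Section 4 use only these propositions, and (i) again excludes reducibility.
\end{proof}

\end{document}
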